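# Plurality Consensus via Gossip: Lower Bounds from Permanents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how fast $n$ nodes can evaluate their opinions when they meet uniformly random partners and exchange short messages. Protocols that move tokens find the exact majority in logarithmic time, whereas the known fast protocols that only *pull* information need a lead of roughly $\sqrt n$ nodes. We prove that no pull protocol finds the exact majority in subpolynomial time. This holds with unique identifiers, unbounded memory, shared randomness and messages of up to $(3/2-\eta)\log n$ bits, for any fixed $\eta>0$. In particular, every message may name its sender.

We also prove polynomial lower bounds for push-and-pull gossip with such messages, and for population protocols with up to $n^{3/2-\eta}$ states. These concern error-free plurality consensus with many opinions, and the bounded-error computation of the number of opinions, the rank of an opinion and the frequency moments. All results follow from one analytic fact: a normalized permanent of order at most $n$, whose columns are chosen from at most $n^{3/2-\eta}$ types, is exponentially close to a combination of product functions of total weight $e^{o(n)}$.

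## 1 Introduction

In *plurality consensus*, each of $n$ nodes starts with one of $k$ opinions, and the nodes have to learn which opinion has the most supporters. Two families of protocols dominate the literature.

The first family moves tokens between nodes. Berenbrink, Friedetzky, Kling, Mallmann-Trenn and Wastell [9] showed that shuffling or balancing tokens finds the plurality on every well-mixing communication pattern, even if it leads by a single node. To run in about the mixing time, their protocols need memory that grows with $k$ or with the inverse bias. In the second family, a node merely reads what a random other node displays. The known fast protocols of this kind need a lead of roughly $\sqrt n$ nodes. It is natural to ask whether these limitations belong to the particular protocols or to the models.

The usual lower-bound tools say little here. Random communication has no small cut, and with unbounded messages every node can collect all opinions in $O(\log n)$ rounds. If there are only $q\ll n$ possible messages, a round has a short description, namely the histogram of its messages. This is no longer true once a message can hold an identifier. All messages of a round may then be different, and their histogram can reveal the entire input.

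In this paper we prove polynomial lower bounds beyond that point, without any assumption on how messages are encoded. We do not try to describe a round. Instead, we use that nodes cannot choose who receives which message. Averaging over the possible deliveries produces a permanent, and we show that this permanent nearly factorizes over the nodes.

### 1.1 Related Work

**Population Protocols.** Exact majority can be computed in $O(\log n)$ parallel time with $O(\log n)$ states [14]. The number of states is optimal under the assumptions of [2]. For $k$ opinions, always-correct protocols need $\Omega(k^2)$ states [19]. Allowing a small error, Bankhamer et al. [4] use $O(k+\log n)$ states and time $O(k\log n+\log^2 n)$. They suggest that a run time of order $n$ divided by the largest support is necessary. Breitkopf et al. [11] study the states needed to rank opinions. Araya and Sudo [3] detect duplicate inputs in time $\tilde O(\sqrt n)$ with polynomially many states.

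**Pull Voting.** Dynamics such as 3-majority and the undecided-state dynamics are well understood; see [7, 8] and, for recent results, [13]. Their lower bounds concern the specific update rule. For arbitrary gossip protocols, majority with a small bias needs $\Omega(\log n)$ rounds [12]. Polynomial lower bounds for rumor spreading are known when pulled messages are noisy [10]. Our messages are noiseless.

**Gossip Aggregation.** Sums can be computed in $O(\log n)$ rounds by pushing fractions of a conserved mass [15]. Su and Vu [21] compute frequency statistics exactly on static well-connected graphs by routing, and approximately by gossip. They point out that a polylogarithmic gossip algorithm would avoid the routing overhead. For exact statistics, we rule this out for messages of up to $(3/2-\eta)\log n$ bits, in the gossip model of Section 2.

**Tools.** We use the classical Gaussian (Wick) formula for permanents [5, 6]. Writing a permanent as an average of products is also the basis of Gurvits's estimator [1]. We use a deterministic sketch in the spirit of Kashin's bound on widths, which we derive from the deviation inequality of [16, 20]. Bounding the weight of a decomposition into products, and then applying a discrepancy bound, is a standard method in communication complexity [17, 18].

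### 1.2 Our Contribution

Let $q$ be the number of possible messages (or states), let $\alpha$ be the bias, and fix $\eta\in(0,1/2]$.

**Pulling.** Our main result, Theorem 1, shows that every pull protocol with $q\le n^{3/2-\eta}$ needs $n^{\eta/18}/(\alpha n)$ rounds, already for two opinions. Thus exact majority takes logarithmic time by token exchange and polynomial time by pulling, even with unbounded memory and messages that name their sender. For very short messages, a simpler version of the proof shows that polylogarithmic time requires a lead of $\sqrt n/\operatorname{polylog} n$.

**Shuffling.** Protocols that push or exchange tokens can compute sums, so two opinions are easy for them. Theorem 8 shows that many opinions are not. With $k=n$ and $q\le n^{3/2-\eta}$, they need time $n^{\eta/21}$ to find the plurality without error. They need the same time to count the opinions, or to rank one of them, with error $1/3$. To our knowledge, these are the first superlogarithmic time lower bounds for such single-output problems that apply to arbitrary population protocols with more states than nodes.

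**Limitations.** The results fall short of a complete answer in three respects. They do not cover messages of $C\log n$ bits for $C\ge 3/2$. The exponents $\eta/18$ and $\eta/21$ are small, and we do not claim that they are tight. Finally, for pushing or exchanging protocols we do not bound plurality consensus itself when a constant error is allowed. Our error-free requirement is also stronger than eventual stabilization.

## 2 Model & General Definitions

There are $n$ nodes, each with an opinion in $[k]=\{1,\dots,k\}$. Opinion $i$ has $n_i$ supporters. The *bias* is the difference between the two largest supports, divided by $n$. A protocol runs for time $T\in\mathbb N$, after which we inspect the output of a uniformly random node. This asks for less than agreement of all nodes. A protocol *solves plurality consensus for bias $\alpha\ge 1/n$* if this output is correct with probability at least $2/3$ whenever the bias is at least $\alpha$. Throughout, $q\ge2$, and $n$ is sufficiently large in terms of $\eta$.

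**Communication Models.** In the gossip models, nodes have unique identifiers, unbounded memory, and shared and private randomness. They know $n$ and the round number. In every round, each node computes one message from $[q]$.

- In a *pull round*, each node reads the message of an independent, uniformly random node. The node that is read is not notified.
- In a *push round*, each node sends its message to an independent, uniformly random node.

A receiver sees only the message. Attaching the sender's identifier multiplies $q$ by $n$. A *pull protocol* has only pull rounds, and a *gossip protocol* has any fixed sequence of push and pull rounds.

A *population protocol* has $q$ states. A node's initial state may depend on its opinion and its index. When an ordered pair of nodes interacts, both states are updated by a rule that may be randomized and may depend on $n$ and the time.

- In the *sequential model*, a time unit consists of $n$ interactions of independent, uniformly random pairs.
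- In the *random matching model*, $n$ is even and a time unit is a uniformly random perfect matching with random orientations.

**Notation.** We write $\log$ for the binary and $\ln$ for the natural logarithm. The closed complex unit disc is $\mathbb D$, and $\mathbf 1$ is the all-ones vector. Norms of vectors are Euclidean, and $\|\cdot\|$ of a matrix is its operator norm. Two functions are *$\zeta$-close* if they differ by at most $\zeta$ everywhere. Once a protocol's own coins are fixed, a node's behavior is a function of its *view*, which consists of its input and the messages it has received.

**Weight.** Let $\mathcal F$ be a compact family of complex functions on a finite set. A function has *weight at most $w$ over $\mathcal F$* if it equals a finite sum $\sum_i c_iF_i$ with $F_i\in\mathcal F$ and $\sum_i|c_i|\le w$. The functions of weight at most $w$ form a compact convex set, so integrals may be used in place of sums. The functions that are $\zeta$-close to this set also form a compact convex set. It therefore suffices to prove approximation statements for every fixed outcome of a protocol's coins.

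## 3 Lower Bound for Pulling

We state the main theorem first. Section 3.1 presents the key lemma, and Section 3.2 contains the proofs.

**Theorem 1.** *Suppose a pull protocol with $q$ messages solves plurality consensus for two opinions and bias $\alpha$ in $T$ rounds.*

*(a) If $q\le n^{3/2-\eta}$ for a fixed $\eta\in(0,1/2]$, then $T\ge n^{\eta/18}/(\alpha n)$.*

*(b) For every $q$, we have $T=\Omega\big(1/(\alpha\sqrt{qn\log n})\big)$.*

Part (b) needs only the histogram of a round, and it is void for $q\ge n$. The main work lies in part (a).

**Corollary 2.** *Consider pull protocols with unbounded memory.*

*(a) Exact majority needs $n^{\Omega(1)}$ rounds, even if each message consists of the sender's identifier and $0.49\log n$ further bits.*

*(b) With messages of $O(\log\log n)$ bits, polylogarithmic time requires $\alpha\ge 1/(\sqrt n\operatorname{polylog} n)$.*

### 3.1 One Round as a Permanent

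Let $\mathcal A\subset\mathbb D^q$ be a finite set of *rows* that contains $\mathbf 1$. For $a\in\mathcal A^N$ and $m\in[q]^N$, define

$$\operatorname{Per}(a,m)=\frac1{N!}\sum_{\pi\in S_N}\prod_{u=1}^N a_u(m_{\pi(u)}).$$

Here $m_1,\dots,m_N$ are messages that are delivered in random order, and the row $a_u$ describes the reaction of receiver $u$ to each possible message. We call a function of $(a,m)$ *split* if it has the form

$$\prod_{u=1}^N f_u(a_u)\prod_{v=1}^N g(m_v),$$

where $f_u$ and $g$ take values in $\mathbb D$ and $f_u(\mathbf 1)=1$. Products of split functions are split.

**Lemma 3.** *There is an absolute constant $c_0\in(0,1]$ such that the following holds for all $1\le N\le n$.*

*(a) $\operatorname{Per}$ has weight at most $(n+1)^q$ over the split functions.*

*(b) Let $0<\varepsilon\le1/20$ and $s\ge\ln\big(2(n+q+|\mathcal A|)\big)$, and suppose that*

$$\max\{q,n\}\cdot s^3\le c_0\,\varepsilon^7n^{3/2}.\tag{1}$$

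*Then $\operatorname{Per}$ is $e^{-4n}$-close to a function of weight at most $e^{100\varepsilon n}$ over the split functions.*

In part (b) the error is much smaller than the inverse of the weight. This is what allows us to apply the lemma for polynomially many rounds. We prove it at the end of this section.

### 3.2 Analysis of Pulling

#### Following a Protocol Backwards

For $C>0$, let

$$\mathbb D_C=\{z:|1-z|^2\le C(1-|z|^2)\}=\tfrac1{1+C}+\tfrac C{1+C}\,\mathbb D .$$

These discs grow with $C$, and all of them touch the unit circle only at $1$. A *$C$-damped product* is a product, over all nodes, of functions of that node's view with values in $\mathbb D_C$.

**Claim 4.** *If $z\in\mathbb D_C$ and $z'\in\mathbb D_{C'}$, then $zz'\in\mathbb D_{C+C'}$. Moreover, $e^{\omega-1}\in\mathbb D_2$ for every $\omega\in\mathbb D$.*

*Proof.* By the triangle inequality and Cauchy–Schwarz,

$$|1-zz'|\le\sqrt C\sqrt{1-|z|^2}+\sqrt{C'}\sqrt{|z|^2(1-|z'|^2)}\le\sqrt{C+C'}\sqrt{1-|zz'|^2}.$$

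The power series of the exponential gives $e^{\omega-1}\in e^{-1}+(1-e^{-1})\mathbb D=\mathbb D_{e-1}\subset\mathbb D_2$. ∎

Encode two opinions by $x\in\{0,1\}^n$, and let $F(x)$ be the probability that the inspected node outputs $1$.

**Lemma 5.** *Let $N=n$ and $\lambda_0\ge0$. Suppose that, whenever $|\mathcal A|\le 2nq^T+1$, the function $\operatorname{Per}$ is $\zeta$-close to a function of weight at most $e^{\lambda_0}$ over the split functions. Put $\lambda=T(\lambda_0+2\ln n)$. Then $F$ is $Te^\lambda\zeta$-close to a function of weight at most $e^\lambda$ over the $(2T+1)$-damped products.*

*Proof.* Fix the protocol's coins and the inspected node. After round $T$, the indicator of output $1$ is a $1$-damped product, because $0,1\in\mathbb D_1$. We now go back one round at a time.

Let $\Phi=\prod_u\varphi_u$ be a $C$-damped product of the views after some round. Write $\varphi_u=1-\gamma+\gamma\omega_u$, where $\gamma=C/(1+C)$ and $|\omega_u|\le1$. Let $\sigma_u$ be the view of $u$ before the round, and let $m_u$ be its message. Define independent random rows by

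$$a_u=\begin{cases}\omega_u(\sigma_u,\cdot)&\text{with probability }\gamma,\\ \mathbf 1&\text{otherwise.}\end{cases}$$

Over all nodes and views, at most $2nq^T+1$ rows can occur.

Pulling is the same as drawing independent uniform nodes $v_1,\dots,v_n$ and delivering their messages in random order. Hence the conditional expectation of $\Phi$, given the earlier views, is

$$\mathbb E_{a,v}\operatorname{Per}\big(a,(m_{v_1},\dots,m_{v_n})\big).$$

Replace $\operatorname{Per}$ by its approximation and consider one split term. Its expectation is

$$\prod_u\big(1-\gamma+\gamma f_u(\omega_u(\sigma_u,\cdot))\big)\cdot\Big(\frac1n\sum_v g(m_v)\Big)^n .$$

The factors of the first product lie in $\mathbb D_C$. Extracting a coefficient of the exponential series gives

$$\Big(\frac1n\sum_v g(m_v)\Big)^n=\frac{n!\,e^n}{n^n}\int_0^{2\pi}e^{-in\theta}\prod_v\exp\big(e^{i\theta}g(m_v)-1\big)\frac{d\theta}{2\pi}.$$

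The prefactor is at most $n^2$. By Claim 4, the conditional expectation of $\Phi$ is therefore $\zeta$-close to a function of weight at most $n^2e^{\lambda_0}$ over the $(C+2)$-damped products.

Apply this to every term, for each of the $T$ rounds. The weights multiply. Each round adds an error of at most $e^\lambda\zeta$, and conditional expectations do not increase earlier errors. ∎

#### Damped Products Cannot Resolve a Small Bias

**Lemma 6.** *Let $1\le\Delta\le\sqrt n$ and $\lambda\ge2\ln n$. Suppose $F\colon\{0,1\}^n\to[0,1]$ is $e^{-n}$-close to a function of weight at most $e^\lambda$ over the $(2T+1)$-damped products. Suppose also that $F(x)\ge2/3$ for $|x|\ge(n+\Delta)/2$ and $F(x)\le1/3$ for $|x|\le(n-\Delta)/2$, where $|x|=\sum_u x_u$. Then $\Delta^2T\lambda\ge c_1n$ for an absolute constant $c_1>0$.*

*Proof.* Let $x$ be uniform. For $j\in\mathbb Z$ put $w(j)=\mathbb E[F(x)\,1\{|x|=j\}]$. Its Fourier transform is $\hat w(y)=\mathbb E[F(x)e^{iy|x|}]$.

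Let $\varphi$ take values in $\mathbb D_{2T+1}$, and let $|y|\le\pi$. Since $1-\cos(y/2)\ge y^2/20$,

$$\big|\mathbb E[\varphi(x_u)e^{iyx_u}]\big|\le1-\frac{1-\cos(y/2)}{2T+2}\le\exp\Big(-\frac{y^2}{80T}\Big).$$

Consequently $|\hat w(y)|\le e^{\lambda-ny^2/(80T)}+e^{-n}$. Put $y_0=\sqrt{160T\lambda/n}$, so that $|\hat w(y)|\le2n^{-2}$ for $y_0\le|y|\le\pi$. It suffices to show $\Delta y_0=\Omega(1)$, and we may assume $y_0\le1$.

We use the standard proof of Bernstein's inequality. Fix a Schwartz function $\psi$ whose Fourier transform takes values in $[0,1]$, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $V(j)=y_0\psi(y_0j)$. By Poisson summation, $\hat V(y)=\hat\psi(y/y_0)$ on $[-\pi,\pi]$. Hence $w$ is $2n^{-2}$-close to the convolution $w*V$. We also have $\sum_j|V(j+1)-V(j)|\le y_0\|\psi'\|_1$ and $\max_j w(j)=O(n^{-1/2})$. Therefore

$$|w(j+1)-w(j)|=O(y_0n^{-1/2}+n^{-2})\quad\text{for all }j.$$

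Let $j_+=\lceil(n+\Delta)/2\rceil$ and $j_-=n-j_+$, so that $j_+-j_-\le3\Delta$. The events $|x|=j_+$ and $|x|=j_-$ have the same probability $p$, and $p=\Omega(n^{-1/2})$ because $\Delta\le\sqrt n$. The assumption on $F$ gives $w(j_+)-w(j_-)\ge p/3$. Comparing the two estimates yields $\Delta y_0=\Omega(1)$. ∎

*Proof of Theorem 1.* Let $\Delta=\alpha n$. Both claims are trivial for $\Delta>\sqrt n$, so assume $\Delta\le\sqrt n$.

For part (b), apply Lemma 5 with $\zeta=0$ and $\lambda_0=q\ln(n+1)$, as provided by Lemma 3(a). Lemma 6 then gives $\Delta^2T^2q\ln n=\Omega(n)$.

For part (a), suppose $T\Delta<n^{\eta/18}$. Choose $\varepsilon=c_2/(T\Delta)^2$, where $c_2=\min\{c_1,1\}/200$. We can take $s=O(T\ln n)$. Condition (1) then holds, because $T^{17}\Delta^{14}\ln^3n=o(n^\eta)$. Lemmas 3(b) and 5 apply with

$$\lambda=T(100\varepsilon n+2\ln n)\le101\,T\varepsilon n\le n,$$

and the error is at most $Te^{\lambda-4n}\le e^{-n}$. But $\Delta^2T\lambda\le101c_2n<c_1n$, which contradicts Lemma 6. ∎

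#### Splitting the Permanent via Gaussians

It remains to prove Lemma 3. We partition the arguments $(a,m)$ into few cells. Within a cell, one Gaussian formula for the permanent is well conditioned for all arguments at once. The cells come from the following sketch.

**Lemma 7.** *There is an absolute constant $C_0\ge1$ with the following property. Let $(\xi_i)_{i\in I}$ be a finite family in the unit ball of a Euclidean space, and let $r\in\mathbb N$. Then there is a map $h\colon I\to\{-2r,\dots,2r\}^r$ such that any two $N$-tuples with $\sum_uh(i_u)=\sum_uh(j_u)$ satisfy*

$$\Big\|\frac1N\sum_u(\xi_{i_u}-\xi_{j_u})\Big\|\le C_0\sqrt{\ln(2|I|)/r}.$$

*Proof.* The deviation inequality [16, Theorem 1.1] states that a matrix $A$ with $r$ rows and independent standard Gaussian entries satisfies, for every bounded set $K$,

$$\mathbb E\sup_{v\in K}\big|\|Av\|-\sqrt r\|v\|\big|\le C\,\mathbb E\sup_{v\in K}|\langle g,v\rangle|.$$

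Here $g$ is a standard Gaussian vector and $C$ is an absolute constant.

Let $K$ be the convex hull of the vectors $\pm\xi_i$. The right-hand side is at most $C\sqrt{2\ln(2|I|)}$. So there is a linear map $J$ into $\mathbb R^r$ with $\big|\|Jv\|-\|v\|\big|\le\kappa_0$ on $K$, where $\kappa_0=C\sqrt{2\ln(2|I|)/r}$.

If $\kappa_0>1$, take $h=0$. Otherwise $\|J\xi_i\|\le2$, and we let $h(i)=\lfloor rJ\xi_i\rfloor$ coordinatewise. The difference $v$ of the two means lies in $2K$, and equal sketches imply $\|Jv\|\le2/\sqrt r$. Hence $\|v\|\le2\kappa_0+2/\sqrt r$. ∎

For any integer-valued map $h$, the indicator of $\sum_uh(i_u)=y$ equals

$$\int_{[0,2\pi]^r}e^{-i\langle\theta,y\rangle}\prod_ue^{i\langle\theta,h(i_u)\rangle}\frac{d\theta}{(2\pi)^r}.\tag{2}$$

Whether the indices are messages or rows, this indicator has weight at most $1$ over the split functions. In the case of rows, we divide each factor by its value at $\mathbf 1$, which has modulus one, and absorb that value into the coefficient.

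*Proof of Lemma 3.* (a) There are at most $(n+1)^q$ histograms of $m$. By (2), the indicator of each has weight at most $1$. Given the histogram, $\operatorname{Per}$ is the average of the split functions $\prod_ua_u(m'_u)$ over all tuples $m'$ with that histogram.

(b) We may assume $0\notin\mathcal A$, since a zero row is handled exactly by setting $f_u(0)=0$. Define

$$\delta=\varepsilon^2,\qquad r=\lceil\varepsilon n/s\rceil,\qquad\kappa=\frac{C_0s}{\sqrt{\varepsilon n}},\qquad D=1+\frac{q\kappa^2}{\varepsilon}.$$

Condition (1) implies $s^3\le c_0\varepsilon^7\sqrt n$. In particular, $1\le s\le\varepsilon n$, $1/\varepsilon\le n$ and $r\le2\varepsilon n/s\le n$. For small enough $c_0$, it also gives

$$\kappa D=\kappa+q\kappa^3/\varepsilon\le(C_0+C_0^3)\,c_0\,\varepsilon^{9/2}\le\delta^2.\tag{3}$$

**Step 1: Cells.** Let $\mu$ be the empirical distribution of $m_1,\dots,m_N$. Apply Lemma 7 to the standard basis vectors $e_1,\dots,e_q$, and group the tuples $m$ by their sketch. In each group, fix the empirical distribution $\tilde\mu$ of one member. All members then satisfy $\|\mu-\tilde\mu\|\le\kappa$. Put

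$$d(j)=\tilde\mu(j)+\kappa^2/\varepsilon\qquad(j\in[q]),$$

so that $\sum_jd(j)=D$.

For a row $b\in\mathcal A$, define $x_b\in\mathbb C^q$ by $x_b(j)=\sqrt{d(j)}\,b(j)$. Then $\|x_b\|^2\le D$. Let

$$Q=\frac1N\sum_ux_{a_u}x_{a_u}^*.$$

Apply Lemma 7 to the matrices $x_bx_b^*/D$ with the Frobenius norm, and group the tuples $a$ by this second sketch. In each group, fix the matrix $\tilde Q$ of one member. By (3), all members satisfy

$$\|Q-\tilde Q\|\le\kappa D\le\delta^2.\tag{4}$$

A *cell* is the set of all $(a,m)$ with given values of both sketches. There are at most $(5n^2)^{2r}\le e^{12\varepsilon n}$ cells, and by (2) the indicator of each has weight at most $1$. It thus suffices to find, for each cell, a function of weight at most $e^{86\varepsilon n}$ that is within $e^{-4n}$ of $\operatorname{Per}$ on that cell. Fix a cell.

**Step 2: A Gaussian formula.** Put $W=\tilde Q+\delta I$, and define

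$$p_b=W^{-1/2}x_b,\qquad y_j=W^{1/2}e_j/\sqrt{d(j)}.$$

These vectors depend only on the cell, and $y_j^*p_b=b(j)$. Let $z\in\mathbb C^q$ be a standard complex Gaussian vector, so $\mathbb E\,zz^*=I$. Wick's formula states that the expectation of $\prod_u(z^*p_u)\prod_v(y_v^*z)$ is the permanent of the matrix $(y_v^*p_u)_{u,v}$. Therefore

$$\operatorname{Per}(a,m)=\mathbb E\,Y,\qquad Y=\frac1{N!}\prod_u(z^*p_{a_u})\prod_v(y_{m_v}^*z).$$

Let $E$ be the span of the eigenvectors of $\tilde Q$ with eigenvalue above $\delta^2$. Since $\operatorname{tr}\tilde Q\le D$, its dimension satisfies $\ell\le D/\delta^2\le1/\kappa\le\sqrt{\varepsilon n}/s$. Hence

$$\varepsilon^{-\ell}\le e^{\varepsilon n}.\tag{5}$$

**Step 3: Bounding the integrand.** Fix $(a,m)$ in the cell. The objects introduced in this step serve only for estimates, so they may depend on $(a,m)$.

Let $\nu(j)=\min\{\mu(j),d(j)\}$ and $t=\kappa^2/\varepsilon$. If $\mu(j)>d(j)$, then $\epsilon_j=\mu(j)-\tilde\mu(j)$ exceeds $t$, and

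$$\mu(j)\ln\frac{\mu(j)}{d(j)}\le(\mu(j)-d(j))+\frac{(\mu(j)-d(j))^2}{d(j)}\le\epsilon_j+\frac{\epsilon_j^2}t\le\frac{2\epsilon_j^2}t.$$

Summing over these $j$ and using $\sum_j\epsilon_j^2\le\kappa^2$ gives

$$\prod_v\frac{\mu(m_v)}{\nu(m_v)}\le e^{2\varepsilon N}.\tag{6}$$

With $\Lambda=\operatorname{diag}(\nu(j)/d(j))\preceq I$, define

$$G_1=\frac1N\sum_up_{a_u}p_{a_u}^*=W^{-1/2}QW^{-1/2},\qquad G_2=\sum_j\nu(j)\,y_jy_j^*=W^{1/2}\Lambda W^{1/2}.$$

Both matrices have rank at most $N$. By (4),

$$G_1\preceq W^{-1/2}(\tilde Q+\delta^2I)W^{-1/2}\preceq I,$$

and the middle matrix has eigenvalues at most $2\delta$ on $E^\perp$. Also $G_2\preceq W$, and $W$ has eigenvalues at most $2\delta$ on $E^\perp$. Finally, (4) gives $W\preceq Q+2\delta I$, so

$$\|G_2\|=\|\Lambda^{1/2}W\Lambda^{1/2}\|\le\operatorname{tr}(\Lambda^{1/2}Q\Lambda^{1/2})+2\delta=\frac1N\sum_{u,j}\nu(j)|a_u(j)|^2+2\delta\le1+2\delta .$$

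Thus $G=(G_1+G_2)/2$ has rank at most $2n$ and norm at most $1+\delta$, and $z^*Gz\le2\delta\|z\|^2$ for $z\in E^\perp$.

Apply the inequality of arithmetic and geometric means to the numbers $|z^*p_{a_u}|^2$, and separately to the numbers $\frac{\nu(m_v)}{\mu(m_v)}|y_{m_v}^*z|^2$. Together with (6), this yields

$$|Y|\le\frac{e^{\varepsilon N}}{N!}(z^*G_1z)^{N/2}(z^*G_2z)^{N/2}\le\frac{e^{\varepsilon N}}{N!}(z^*Gz)^N.$$

Write $z=z_E+z_\perp$ with $z_E\in E$ and $z_\perp\in E^\perp$. Let $\Gamma$ be the squared norm of the projection of $z_\perp$ onto the range of the compression of $G$ to $E^\perp$. It is a sum of at most $2n$ independent exponential variables of mean $1$, and $z_\perp^*Gz_\perp\le2\delta\Gamma$. Therefore

$$z^*Gz\le(1+\varepsilon)\,z_E^*Gz_E+\frac2\varepsilon\,z_\perp^*Gz_\perp\le(1+\varepsilon)(1+\delta)\|z_E\|^2+4\varepsilon\Gamma .$$

Now use $X^N/N!\le\beta^{-N}e^{\beta X}$ with $\beta=1-3\varepsilon$. Since $\beta(1+\varepsilon)(1+\delta)\le1-\varepsilon$ and $1/\beta\le e^{4\varepsilon}$, we obtain

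$$|Y|\le\exp\big(5\varepsilon n+(1-\varepsilon)\|z_E\|^2+4\varepsilon\Gamma\big).\tag{7}$$

**Step 4: Changing the measure and clipping.** Let $\mathbb E'$ denote expectation when $z_E$ has covariance $I/\varepsilon$ and $z_\perp$ is unchanged. Then

$$\operatorname{Per}(a,m)=\mathbb E'\,Y',\qquad Y'=\varepsilon^{-\ell}e^{-(1-\varepsilon)\|z_E\|^2}\,Y.$$

The new measure and the additional factor depend only on the cell. By (5) and (7), we have $|Y'|\le e^{6\varepsilon n+4\varepsilon\Gamma}$ on the cell.

Put $L=86\varepsilon n$. Almost surely, all numbers $z^*p_b$ and $y_j^*z$ are nonzero. Define

$$\hat Y=\frac{Y'}{|Y'|}\,e^{L-|\ln|Y'|-L|}=e^L\int_{\mathbb R}\frac{Y'}{|Y'|}\,|Y'|^{i\xi}\,e^{-i\xi L}\,\frac{d\xi}{\pi(1+\xi^2)} .$$

For fixed $z$ and $\xi$, the integrand is a constant of modulus one times a split function. Indeed, it factors over the rows and messages into terms of modulus one, and these can be normalized as after (2). Hence $\mathbb E'\hat Y$ has weight at most $e^L$.

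If $|Y'|\le e^L$, then $\hat Y=Y'$. Otherwise $|Y'-\hat Y|\le|Y'|$, and on the cell this case requires $\Gamma>20n$. Since $\mathbb E'e^{\Gamma/2}\le4^n$ and $\varepsilon\le1/20$,

$$|\operatorname{Per}(a,m)-\mathbb E'\hat Y|\le e^{6\varepsilon n}\,\mathbb E'\big[e^{4\varepsilon\Gamma}1\{\Gamma>20n\}\big]\le e^{86\varepsilon n-10n}\,4^n\le e^{-4n}.$$

Multiply each of these approximations by the indicator of its cell and add them up. The total weight is at most $e^{98\varepsilon n}$. Every argument lies in exactly one cell, so the error remains at most $e^{-4n}$. ∎

## 4 Lower Bound for Shuffling

When messages are pushed or exchanged, conserved quantities can be aggregated exactly, and the damping of Lemma 5 disappears. Lemma 3 still applies, and it rules out problems that require many opinions to be compared.

**Theorem 8.** *Fix $\eta\in(0,1/2]$, and let $k=n$ and $q\le n^{3/2-\eta}$. Consider a gossip protocol with $q$ messages, or a population protocol with $q$ states in the sequential or the random matching model. Each of the following tasks requires time $T\ge n^{\eta/21}$.*

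*(a) Plurality consensus without error. More generally, on every input the inspected node may answer "undecided" with probability at most $1/2$, and may name an opinion whose support is not maximal with probability at most $e^{-n}$.*

*(b) Determining, with probability at least $2/3$, how many opinions have more supporters than opinion $1$.*

*(c) Computing $\sum_{i:n_i>0}g(n_i)$ exactly with probability at least $2/3$, for any real function $g$ with $g(4)\ne2g(2)$.*

**Shuffle Protocols.** We treat all models at once. A *shuffle protocol* runs on finitely many processors with unbounded memory, each with at most $n$ possible inputs. Public randomness, independent of the inputs, selects a *script*. The script fixes all local computations, an output processor, and a sequence of operations of two kinds.

- A *shuffle* lists $N\le n$ messages from $[q]$ and $N$ distinct receivers. Each message is a prescribed function of one processor's view, and a processor may contribute several messages. A fresh, uniformly random bijection delivers the messages to the receivers.
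- A *direct message* is an element of $[q]$ sent from a prescribed processor to a special processor, the *coordinator*. The coordinator is never a receiver of a shuffle.

The output lies in $\mathbb D$. A *product* is now a product, over all processors, of $\mathbb D$-valued functions of their views. Call a script *good* if it has $R\le n^{\eta/10}/\ln n$ shuffles and $B$ direct messages with $B\ln q\le n/200$.

**Lemma 9.** *Let $q\le n^{3/2-\eta}$. For a good script, the expected output, as a function of the inputs, is $e^{-n}$-close to a function of weight at most $e^{n/100}$ over the products.*

*Proof.* We may assume $R\ge1$. The output itself is a product, and we go through the operations backwards.

For a direct message $m$ received in view $\sigma$, write

$$\varphi(\sigma,m)=\sum_{j\in[q]}\varphi(\sigma,j)\,1\{m=j\}.$$

This turns a product into a sum of $q$ products of the earlier views.

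For a shuffle, the expectation of the receivers' factors is $\operatorname{Per}(a,m)$, where $a_u=\varphi_u(\sigma_u,\cdot)$. There are at most $n^2q^R+1$ possible rows, including $\mathbf 1$, so we can take $s=O(R\ln n)$. Choose $\varepsilon=1/(20000R)$. Condition (1) holds because $R^{10}\ln^3n=o(n^\eta)$. Each factor of a split function depends on the view of a single processor. Thus Lemma 3(b) replaces a product by a function of weight at most $e^{n/(200R)}$, at an error of $e^{-4n}$.

The final weight is at most $e^{n/200}q^B\le e^{n/100}$. The total error is at most $Re^{n/100-4n}\le e^{-n}$. ∎

**Lemma 10.** *Every protocol as in Theorem 8 with $T<n^{\eta/21}$ can be simulated exactly by a shuffle protocol whose script is good with probability at least $9/10$.*

*Proof.* There is one processor for each node, plus the coordinator. The protocol's coins are part of the script.

For a pull round, the script draws $n$ independent uniform senders, and one shuffle delivers their messages to the $n$ nodes.

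For a push round, the script draws the in-degrees of all nodes. Given the in-degrees, the senders are assigned to the incoming slots uniformly at random. Let layer $j$ consist of the nodes with in-degree at least $j$. The script partitions the senders uniformly into groups whose sizes equal the layer sizes, and each layer is served by one shuffle. With probability $1-o(1)$, no in-degree in any round exceeds $\ln n$. In that case $R\le T\ln n$ and $B=0$.

For a population protocol, regard the $n$ current states as items held by processors. The script always determines which processor holds which item. Only the multiset of states matters, since transitions depend only on states and the inspected node is uniform.

In the random matching model, the script splits the items uniformly into initiators and responders. Two shuffles deliver one item of each kind to each of $n/2$ processors, which apply the transition and keep the results. This gives $R=2T$ and $B=0$.

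In the sequential model, cut the $nT$ interactions into batches of at most $b=\lfloor n/(24000\,T\ln n)\rfloor$ interactions. Executing a batch is equivalent to drawing its interactions on $n$ labels and assigning the items to the labels by a uniform bijection. Call an interaction *isolated* if its labels occur in no other interaction of the batch.

The script draws the interactions. It also draws the following part of the bijection: the set of items that initiate isolated interactions, the set that responds in them, and the item of each label in a non-isolated interaction. Given this, the initiators and the responders are assigned to the isolated interactions by two independent uniform bijections, which we realize by two shuffles. The items of non-isolated interactions are sent directly to the coordinator, which executes these interactions in order and keeps the results. All other items stay where they are.

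This uses $R=O(T^2\ln n)$ shuffles, which is within the bound for a good script. Two interactions share a label with probability at most $4/n$. So the expected total number of non-isolated interactions is at most $4bT$. By Markov's inequality, $B\le80bT$ with probability at least $9/10$, and then $B\ln q\le n/200$.

In all models, the script finally selects the node or item to be inspected. ∎

*Proof of Theorem 8.* Suppose $T<n^{\eta/21}$, and let $M=\lfloor(n-3)/4\rfloor$. We construct an input for each $x,y\in\{0,1\}^M$.

Three nodes have opinion $1$. For each $j\in[M]$ there are two pairs of nodes and three opinions $o_j,o_j',o_j''$ reserved for them. Both nodes of the first pair hold $o_j$ if $x_j=1$, and $o'_j$ otherwise. Both nodes of the second pair hold $o_j$ if $y_j=1$, and $o''_j$ otherwise. Each of the at most three remaining nodes has an opinion of its own. This uses at most $n$ opinions.

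Index $j$ contributes one opinion with four supporters if $x_j=y_j=1$, and two opinions with two supporters otherwise. Write $\langle x,y\rangle=\sum_jx_jy_j$. Opinion $1$ is the unique plurality if $\langle x,y\rangle=0$, and its support is not maximal otherwise. The quantities in (b) and (c) both have the form $A_0+A_1\langle x,y\rangle$ with $A_1\ne0$.

Simulate the protocol by Lemma 10, and convert its answer into an element of $\mathbb D$ as follows.

- For (a), take the indicator that the answer is opinion $1$.
- For (b) and (c), map an answer $t$ to $e^{i\pi(t-A_0)/A_1}$.
- In all cases, output $0$ if the script is not good.

Let $F(x,y)$ be the expected output, and let

$$\Sigma=\sum_{x,y}(-1)^{\langle x,y\rangle}F(x,y).$$

On our inputs, every product has the form $f(x)f'(y)$ with $|f|,|f'|\le1$. The matrix $((-1)^{\langle x,y\rangle})_{x,y}$ has operator norm $2^{M/2}$, so a product contributes at most $8^{M/2}$ in absolute value to such a sum. Lemma 9 gives

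$$|\Sigma|\le e^{n/100}\,8^{M/2}+e^{-n}\,4^M.\tag{8}$$

For (a), we have $F\ge2/5-e^{-n}$ on the $3^M$ pairs with $\langle x,y\rangle=0$, and $0\le F\le e^{-n}$ on all other pairs. Hence $\Sigma\ge\frac25\,3^M-e^{-n}4^M$.

For (b) and (c), each term of $\Sigma$ has real part at least $\frac23-\frac1{10}-\frac13=\frac7{30}$. Hence $\operatorname{Re}\Sigma\ge\frac7{30}\,4^M$.

In either case, (8) implies $\frac15\,3^M\le e^{n/100}\,8^{M/2}$ for large $n$. This is false, because $M\ln(3/\sqrt8)\ge n/70$ for large $n$. ∎

Suitable choices of $g$ in part (c) give the following examples.

**Corollary 11.** *In the setting of Theorem 8, time $n^{\eta/21}$ is needed to compute exactly, with probability at least $2/3$,*

*(a) the number of distinct opinions,*

*(b) the frequency moment $\sum_in_i^p$ for any $p>0$ with $p\ne1$, or*

*(c) the empirical entropy of the opinions.*

## References

[1] S. Aaronson and T. Hance. Generalizing and derandomizing Gurvits's approximation algorithm for the permanent. arXiv:1212.0025.

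[2] D. Alistarh, J. Aspnes and R. Gelashvili. Space-optimal majority in population protocols. SODA 2018.

[3] T. Araya and Y. Sudo. Sublinear-time collision detection with a polynomial number of states in population protocols. arXiv:2411.09957.

[4] G. Bankhamer, P. Berenbrink, F. Biermeier, R. Elsässer, H. Hosseinpour, D. Kaaser and P. Kling. Population protocols for exact plurality consensus. PODC 2022; arXiv:2402.06471.

[5] A. Barvinok. *Combinatorics and Complexity of Partition Functions*, Section 3.1.4. Springer, 2016.

[6] A. Barvinok. A remark on approximating permanents of positive definite matrices. arXiv:2005.06344.

[7] L. Becchetti, A. Clementi, E. Natale, F. Pasquale and R. Silvestri. Plurality consensus in the gossip model. SODA 2015.

[8] L. Becchetti, A. Clementi, E. Natale, F. Pasquale, R. Silvestri and L. Trevisan. Simple dynamics for plurality consensus. *Distributed Computing* 30(4), 2017.

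[9] P. Berenbrink, T. Friedetzky, P. Kling, F. Mallmann-Trenn and C. Wastell. Plurality consensus via shuffling: Lessons learned from load balancing. arXiv:1602.01342.

[10] L. Boczkowski, O. Feinerman, A. Korman and E. Natale. Limits for rumor spreading in stochastic populations. arXiv:1712.08507.

[11] T.-L. Breitkopf, J. Dallot, A. El-Hayek and S. Schmid. Ranking opinions with few states in population protocols. arXiv:2605.18707.

[12] A. Clementi, L. Gualà, E. Natale, F. Pasquale, G. Scornavacca and L. Trevisan. Consensus needs broadcast in noiseless models but can be exponentially easier in the presence of noise. arXiv:1807.05626.

[13] F. d'Amore, J. Rybicki, N. Shimizu, T. Shiraga and R. Vacus. Nearly-optimal time-sample trade-off in consensus dynamics. arXiv:2610.40562.

[14] D. Doty, M. Eftekhari, L. Gąsieniec, E. Severson, G. Stachowiak and P. Uznański. A time and space optimal stable population protocol solving exact majority. FOCS 2021.

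[15] D. Kempe, A. Dobra and J. Gehrke. Gossip-based computation of aggregate information. FOCS 2003.

[16] C. Liaw, A. Mehrabian, Y. Plan and R. Vershynin. A simple tool for bounding the deviation of random matrices on geometric sets. arXiv:1603.00897.

[17] T. Lee and A. Shraibman. Lower bounds in communication complexity. *Foundations and Trends in Theoretical Computer Science* 3(4), 2009.

[18] N. Linial and A. Shraibman. Lower bounds in communication complexity based on factorization norms. *Random Structures & Algorithms* 34(3), 2009.

[19] E. Natale and I. Ramezani. On the necessary memory to compute the plurality in multi-agent systems. arXiv:1901.06549.

[20] G. Schechtman. Two observations regarding embedding subsets of Euclidean spaces in normed spaces. *Advances in Mathematics* 200(1), 2006.

[21] H.-H. Su and H. T. Vu. Distributed data summarization in well-connected networks. DISC 2019; arXiv:1908.00236.
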